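\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\G}{\mathcal G}
\newcommand{\e}{\varepsilon}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\h}{\hookrightarrow_h}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\girth}{girth}
\DeclareMathOperator{\Vis}{Vis}
\DeclareMathOperator{\QI}{QI}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title{Coarse rigidity of generic marked groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Minasyan, Osin and Witzel gave a criterion for every comeagre subset of a closed set of marked groups to meet $2^{\aleph_0}$ quasi-isometry classes. For limits of hyperbolic or acylindrically hyperbolic groups with trivial finite radical, we strengthen this diversity to rigidity. Every coarse embedding of a generic group into itself, and even every regular map, is at finite distance from a left translation. Consequently, quasi-isometry, mutual coarse embeddability and isomorphism coincide on a comeagre set. Moreover, every comeagre set contains a Cantor set of groups with no regular maps between distinct members. These groups can be simple torsion groups or torsion-free Tarski Monsters.
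\end{abstract}

\maketitle

\section{Introduction}

A map between finitely generated groups is \emph{regular} if it is Lipschitz and its fibres have uniformly bounded size \cite{BST}. This is a very permissive notion of a geometric inclusion: quasi-isometries, coarse embeddings and inclusions of subgroups are all regular, and so is the folding $n\mapsto |n|$ of $\Z$.

Continuous families of non-quasi-isometric groups go back to Grigorchuk \cite{Gri} and Bowditch \cite{Bow98}. Minasyan, Osin and Witzel found a common source of such families in the space $\G$ of finitely generated marked groups. By \cite[Theorem 1.1]{MOW}, if $\mathcal S\subseteq\G$ is closed and non-empty and no non-empty open subset of $\mathcal S$ lies in one quasi-isometry class, then every comeagre subset of $\mathcal S$ meets $2^{\aleph_0}$ classes; see \cite{CF} for a later application. For regular maps, Hume \cite{Hum} constructed $2^{\aleph_0}$ groups no two of which admit regular maps in both directions. More recently, Tucker-Drob \cite{TD} showed that no finitely generated group receives regular maps from all the others.

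The theorem of Minasyan, Osin and Witzel counts the classes that meet a comeagre set. Our goal is to determine the quasi-isometry relation itself on such a set, and to do the same for regular maps.

Call a finitely generated group $G$ \emph{rigid} if every regular map $G\to G$ is at finite distance from a unique left translation. This is more demanding than the usual strong form of quasi-isometric rigidity, known for instance for most extended mapping class groups \cite{BKMM}, since the map need not be coarsely injective or coarsely surjective.

Let $\mathcal A_0\subseteq \G$ be the set of acylindrically hyperbolic groups without non-trivial finite normal subgroups. Let $\mathcal H_0$ consist of its hyperbolic members, and $\mathcal H_{tf}$ of its torsion-free hyperbolic members. We call a subset of $\mathcal A_0$ \emph{flexible} if it is stable under two standard kinds of small cancellation quotients (Definition \ref{flex}). The sets $\mathcal A_0$, $\mathcal H_0$ and $\mathcal H_{tf}$ are flexible, as are the other sets used to produce monsters in \cite[Section 4]{MOW}.

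\begin{thm}\label{main}
Let $\mathcal S\subseteq\G$ be the closure of a non-empty flexible set, and let $\mathcal D$ be the set of rigid groups in $\mathcal S$.
\begin{enumerate}
\item[(a)] $\mathcal D$ is a dense $G_\delta$-subset of $\mathcal S$.
\item[(b)] Two groups from $\mathcal D$ admitting regular maps in both directions are isomorphic. In particular, quasi-isometry coincides with isomorphism on $\mathcal D$. If an arbitrary finitely generated group $L$ admits regular maps to and from $G\in\mathcal D$, then there is a homomorphism $L\to G$ with finite kernel and finite index image.
\item[(c)] Every comeagre subset of $\mathcal S$ contains a Cantor set of rigid groups, none of which admits a regular map to another.
\end{enumerate}
\end{thm}

Part (c) contains the conclusion of \cite[Theorem 1.1]{MOW} for these sets. Some additional hypothesis is unavoidable: under the assumptions of that theorem alone, quasi-isometry may differ from isomorphism on every comeagre set (Example \ref{sharp}). For arbitrary closed sets we have the following criterion.

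\begin{thm}\label{Gd}
Rigid groups form a $G_\delta$-subset of $\G$. Parts (a) and (b) of Theorem \ref{main} hold for every closed set $\mathcal S\subseteq\G$ in which each non-empty open subset contains a rigid group.
\end{thm}

Rigidity can be combined with any other generic property. This strengthens Corollaries 1.4, 1.5 and 4.10 of \cite{MOW}. By a \emph{rigid family} we mean a family of $2^{\aleph_0}$ rigid groups, none of which admits a regular map to another.

\begin{cor}\label{monsters}
There is a rigid family of elementarily equivalent groups that are simple, torsion, verbally complete, and quotients of all non-elementary hyperbolic groups. There is also a rigid family of torsion-free Tarski Monsters.
\end{cor}

\begin{cor}\label{emb}
Every finitely generated acylindrically hyperbolic group has a rigid family of quotients. Every countable group embeds in all members of some rigid family.
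\end{cor}

A regular map can collapse any single long cycle, so we work with highly connected relations. We impose relations read along a tree of large random graphs and show that a regular map with given constants must send most of each graph near a graph of the same type. This forces it to be close to a translation on a free subgroup. A second quotient then makes this subgroup the whole group.

Several ingredients are borrowed. The compactness argument is that of Thomas \cite{Tho}, and the use of Mycielski's theorem follows \cite{MOW}. Random labellings of graphs are due to Gromov \cite{Gro}; see also \cite{Osa}. Obstructing regular maps by counting graphs is the method of \cite{TD}, which we adapt to large subsets and to Schreier graphs.

We leave one question open. We do not know whether $\overline{\mathcal H}_{tf}$ has a comeagre subset on which a regular map in just one direction forces isomorphism.

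\section{Preliminaries}

We write $|\cdot|_X$, $d_X$ and $\Cay(G,X)$ for the word length, the word metric and the Cayley graph, and keep the letter $X$ for the image of $X$ in a quotient. The closed $a$-neighbourhood of a set $A$ is $A^{+a}$, and $(x|y)_w=\frac12(d(w,x)+d(w,y)-d(x,y))$. The space $\G$ is Polish, and a sequence converges in it if the labelled balls of each radius stabilize; see \cite[Sections 2 and 3]{MOW}.

A map between marked groups is \emph{$C$-regular} if it is $C$-Lipschitz and its fibres have at most $C$ elements.

\begin{lem}\label{compact}
Let $G_i\to G$ and $L_i\to L$ in $\G$, and let $f_i\colon G_i\to L_i$ be $C$-regular with $f_i(1)=1$. Then some subsequence eventually agrees on every ball with a $C$-regular map $G\to L$.
\end{lem}

\begin{proof}
The map $f_i$ sends the ball of radius $m$ into the ball of radius $Cm$, which leaves finitely many possibilities. Take a diagonal subsequence, and note that $C$-regularity can be checked on finite sets.
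\end{proof}

A subgroup $F\le H$ is \emph{hyperbolically embedded}, written $F\h H$, if there is $Z_0\subseteq H$ with the following two properties. The graph $\Cay(H,Z_0\sqcup F)$ is connected and hyperbolic. For each $m$, only finitely many elements of $F$ are joined to $1$ by \emph{admissible} paths of length at most $m$, that is, by paths using no edges of the subgraph $\Cay(F,F)$.

Such subgroups are almost malnormal, hence malnormal if torsion-free, and the relation $\h$ is transitive \cite[Propositions 4.33, 4.35]{DGO}. A group in $\mathcal A_0$ has hyperbolically embedded free subgroups of all finite ranks, and its non-trivial conjugacy classes are infinite \cite[Theorems 2.24, 2.35]{DGO}.

\begin{lem}\label{retr}
Let $F\h H$ be free with a fixed finite basis and word metric $d_F$. Let $Z$ be the union of $Z_0$ and the basis. Then $\Cay(H,Z)$ is hyperbolic and the following hold.
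\begin{enumerate}
\item[(a)] There are $\kappa\ge1$ and a $\kappa$-Lipschitz map $r\colon (H,d_Z)\to(F,d_F)$ with $r(1)=1$ and $r(fh)=fr(h)$ for all $f\in F$, $h\in H$.
\item[(b)] For each $a$, the diameters of $F^{+a}\cap hF^{+a}$, $h\notin F$, in $(H,d_Z)$ are uniformly bounded.
\end{enumerate}
\end{lem}

\begin{proof}
Hyperbolicity is a case of \cite[Proposition 4.35]{DGO}.

(a) Let $r(h)$ be a vertex of $F$ nearest to $h$ in $\Cay(H,Z_0\sqcup F)$, chosen equivariantly. Let $d_Z(h,h')=1$. If $h,h'\in F$, they differ by a basis letter or are joined by an admissible edge. Otherwise consider geodesics $[r(h),h]$ and $[r(h'),h']$. Their Hausdorff distance is at most a uniform integer $a$. If the first has length at most $a+1$, join them by the edge $hh'$. If not, follow the first for $a+1$ steps, cross to the second in at most $a$ steps, and descend to $r(h')$. Either way we obtain an admissible path of bounded length, so $r(h)^{-1}r(h')$ takes finitely many values.

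(b) Let $x_1,x_2$ lie in the intersection. Take a path of length at most $2a$ from $F$ to $hF$ through $x_j$, and let $f_j$ be its last vertex in $F$. The terminal parts of these paths and one edge in $hF$ form an admissible path of length at most $4a+1$ from $f_1$ to $f_2$. Thus $d_Z(f_1,f_2)$, and hence $d_Z(x_1,x_2)$, is bounded.
\end{proof}

We use geometric small cancellation theory, due to Gromov and Delzant \cite{DG}, in the following form. See \cite[Section 5.1 and Propositions 5.28, 6.23]{DGO}, and compare \cite[Propositions 3.15, 6.7]{Cou}. The space $W$ below is obtained from a rescaled Cayley graph by attaching hyperbolic cones of a large fixed radius along the translates of a neighbourhood of $Y$. Part (d) is a weak form of the Greendlinger lemma for rotating families.

\begin{thm}\label{SC}
There are universal constants $\delta>0$ and $0<\lambda<1/8$ with the following property. Let $\Cay(H,Z)$ be $\theta$-hyperbolic, $\theta\ge1$. Let $1\ne R\lhd Q\le H$, and let $Y\subseteq H$ be non-empty, $Q$-invariant and $\theta$-quasiconvex. Put
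\[
\rho=\min\{d_Z(h,kh)\mid h\in H,\ k\in R\setminus\{1\}\},\qquad K=\ncl{R}\lhd H .
\]
Suppose that $\theta\le\lambda\rho$ and $\diam(Y^{+100\theta}\cap hY^{+100\theta})\le\lambda\rho$ for all $h\in H\setminus Q$. Then $H$ acts isometrically on a length space $W$ with two points $o,c$ such that:
\begin{enumerate}
\item[(a)] $\overline W=K\backslash W$ is a length space in which $(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta$ for all $x,y,z,w$;
\item[(b)] the stabilizer of $c$ is $Q$, distinct points of $Hc$ are at least $10^4\delta$ apart, and $d(o,Hc)>100\delta$;
\item[(c)] $d(o,ho)\le\delta$ whenever $|h|_Z\le\theta$;
\item[(d)] if $k\in K\setminus\{1\}$ and $d(x,kx)\le100\delta$, then $k\in hRh^{-1}$ for some $h\in H$ with $d(x,hc)\le d(x,kx)+\delta$.
\end{enumerate}
\end{thm}

The points of $Hc$ and their images in $\overline W$ are called \emph{apices}. Bars denote images in $\overline W$ and in $\overline H=H/K$.

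\begin{cor}\label{tf}
In this setting, $K$ has no non-trivial elements of $Z$-length at most $\theta$. If $H$ and $Q/R$ are torsion-free, then so is $\overline H$.
\end{cor}

\begin{proof}
The first claim follows from (b)--(d). By (a) and the usual circumcentre argument, a finite subgroup $E\le\overline H$ has an orbit $E\bar x$ of diameter at most $10\delta$. If $\bar x$ is within $100\delta$ of an apex, then $E$ fixes that apex. So it embeds in $Q/(Q\cap K)$, which equals $Q/R$ by (d). Otherwise lift each $e\in E$ to an element $\tilde e\in H$ moving a fixed lift $x$ of $\bar x$ by at most $11\delta$. The element $(\widetilde{e_1e_2})^{-1}\tilde e_1\tilde e_2\in K$ moves $x$ by at most $33\delta$ and is trivial by (d). Hence $E$ embeds in $H$.
\end{proof}

A statement holds for \emph{sufficiently deep} $N\lhd F$ if it holds for all $N$ avoiding some fixed finite subset of $F\setminus\{1\}$.

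\begin{thm}[Dehn filling]\label{fill}
Let $F\h H$ be free of finite rank. For sufficiently deep $N\lhd F$, the group $\overline H=H/\ncl N$ has the following properties.
\begin{enumerate}
\item[(a)] $F/N$ embeds in $\overline H$ as a hyperbolically embedded subgroup.
\item[(b)] If $H$ is hyperbolic relative to a given collection $\{F,P_1,\dots,P_m\}$, then each $P_i$ embeds and $\overline H$ is hyperbolic relative to $\{F/N,P_1,\dots,P_m\}$.
\item[(c)] The map $H\to\overline H$ is injective on a prescribed finite set. If $H$ and $F/N$ are torsion-free, then so is $\overline H$.
\end{enumerate}
\end{thm}

Part (a) is \cite[Theorem 2.27]{DGO} and part (b) is \cite[Theorem 1.1]{Osi07}. Part (c) follows from Lemma \ref{retr} and Corollary \ref{tf} with $Q=Y=F$, $R=N$ and $\theta$ large.

Following \cite{Hul}, call $S\le H$ \emph{suitable} if it is not virtually cyclic, normalizes no non-trivial finite subgroup, and contains a loxodromic element for some acylindrical action of $H$ on a hyperbolic Cayley graph.

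\begin{lem}\label{suit}
Let $P\h H$ be a torsion-free hyperbolic group and let $S\le P$ be non-abelian and free. Then every non-trivial element of $H$ has infinitely many $S$-conjugates, and $S$ is suitable. In particular, $H\in\mathcal A_0$ if $H$ is finitely generated.
\end{lem}

\begin{proof}
An element with finitely many $S$-conjugates centralizes a finite index subgroup of $S$. It lies in $P$ by almost malnormality, and it is trivial because non-trivial elements of $P$ have cyclic centralizers. So $S$ normalizes no non-trivial finite subgroup. Each $s\in S\setminus\{1\}$ lies in a maximal cyclic subgroup of $P$, which is hyperbolically embedded in $P$ and hence in $H$. By \cite[Theorem 1.4]{Osi16}, $s$ is loxodromic for an action of the required kind.
\end{proof}

\begin{defn}\label{flex}
A set $\mathcal C\subseteq\mathcal A_0$ is \emph{flexible} if every $(H,X)\in\mathcal C$ satisfies the following.
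\begin{enumerate}
\item[(F1)] For each $k\ge2$ there is a free subgroup $F\h H$ of rank $k$ such that $(H/\ncl N,X)\in\mathcal C$ whenever $N\lhd F$ is sufficiently deep and $F/N$ is non-cyclic, torsion-free and hyperbolic.
\item[(F2)] For each suitable $S\le H$, every neighbourhood of $(H,X)$ contains a quotient of $H$ that belongs to $\mathcal C$ and equals the image of $S$.
\end{enumerate}
\end{defn}

\section{Rigid groups in the space of marked groups}

Let $(G,X)\in\G$ and let $U$ be a finite set of words in $X^{\pm1}$. Denote by $U_m\subseteq G$ the set of products of at most $m$ elements of $U^{\pm1}$. A map $f\colon G\to G$ is \emph{$D$-close to $\gamma\in G$ on a set $A$} if $d_X(f(g),\gamma g)\le D$ for all $g\in A$. We say that $(G,X)$ satisfies the condition $\mathrm L(C,U,D,m)$ if:
\begin{enumerate}
\item[(L1)] for each $g\in G\setminus\{1\}$ there is $u\in U_m$ with $|u^{-1}gu|_X>2D$;
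\item[(L2)] each $C$-regular map $G\to G$ is $D$-close to some element of $G$ on $U_{m+1}$.
\end{enumerate}

\begin{lem}\label{local}
\begin{enumerate}
\item[(a)] Assume (L1). If a map is $D$-close to $\gamma$ on $gU_{m+1}$ and to $\gamma'$ on $g'U_{m+1}$, where $g'\in gU_1$, then $\gamma=\gamma'$.
\item[(b)] If $\mathrm L(C,U,D,m)$ holds, then each $C$-regular map $G\to G$ is $D$-close to some element of $G$ on $\langle U\rangle$.
\item[(c)] The condition $\mathrm L(C,U,D,m)$ is open.
\end{enumerate}
\end{lem}

\begin{proof}
Both sets in (a) contain $g'U_m$. Hence $h=(g')^{-1}\gamma^{-1}\gamma'g'$ satisfies $|u^{-1}hu|_X\le2D$ for all $u\in U_m$, and $h=1$. For (b), apply (L2) to the maps $x\mapsto f(gx)$, $g\in\langle U\rangle$, and use (a). For (c), note that (L1) is automatic when $|g|_X>2D$, so it depends only on a finite ball. The failure of (L2) is a closed condition by Lemma \ref{compact}.
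\end{proof}

Let $\mathcal R_C$ be the open set of all $(G,X)$ satisfying $\mathrm L(C,X,D,m)$ for some integers $D\ge C$ and $m$.

\begin{prop}\label{RC}
A marked group is rigid if and only if it belongs to $\bigcap_{C\in\N}\mathcal R_C$.
\end{prop}

\begin{proof}
Distinct left translations are always at infinite distance if and only if all non-trivial conjugacy classes are infinite. The latter follows from (L1) for arbitrarily large $D$. So the ``if'' part follows from Lemma \ref{local}(b).

Conversely, let $G$ be rigid. For each $D$ choose $m_D$ such that (L1) holds with $U=X$. Call a point \emph{$D$-bad} for a map $f$ if $f$ is not $D$-close to any element of $G$ on the ball of radius $m_D+1$ around it. If a ball has no $D$-bad points, then $f$ is $D$-close to a single element on that ball, by Lemma \ref{local}(a). Thus each $(D+1)$-bad point is within $m_{D+1}+1$ of a $D$-bad point.

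Suppose $G\notin\mathcal R_C$. For each $j\ge C$ there is a $C$-regular map $f_j$ with a $j$-bad point. Descend from it to a $C$-bad point. Composing with translations, we may assume that this point is $1$ and $f_j(1)=1$. For $C\le D\le j$, the map $f_j$ now has a $D$-bad point whose length is bounded in terms of $D$. A pointwise limit of the $f_j$ is regular and has $D$-bad points for all $D\ge C$. This contradicts rigidity.
\end{proof}

\begin{prop}\label{both}
Let $G$ be rigid, let $L$ be finitely generated, and let $f\colon G\to L$ and $h\colon L\to G$ be regular. Then there is a homomorphism $L\to G$ with finite kernel and finite index image. If $L$ is rigid, then $L\cong G$.
\end{prop}

\begin{proof}
The maps $g\mapsto h(lf(g))$, $l\in L$, are $C$-regular for a common $C$. By Proposition \ref{RC} and Lemma \ref{local}(b), there are $D$ and $\gamma\colon L\to G$ with
\begin{equation}\label{gam}
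d(h(lf(g)),\gamma(l)g)\le D\qquad\text{for all } l\in L,\ g\in G.
\end{equation}
Write $l\sim l'$ if $\gamma(xl)^{-1}\gamma(xl')$ does not depend on $x\in L$. This is a left-invariant equivalence relation, so its classes are the cosets of a subgroup $L_0$.

Let $l_1,\dots,l_m$ be pairwise inequivalent. Put $\beta_i(x)=\gamma(xl_i)\gamma(l_i)^{-1}$ and $y_i(g)=l_if(\gamma(l_i)^{-1}g)$. By \eqref{gam},
\[
d(h(xy_i(g)),\beta_i(x)g)\le D\qquad\text{for all } x\in L,\ g\in G.
\]
For $i\ne j$ there is $x$ with $c_{ij}=\beta_i(x)^{-1}\beta_j(x)\ne1$. The equality $y_i(g)=y_j(g)$ implies $|g^{-1}c_{ij}g|\le2D$. This confines $g$ to finitely many cosets of the centralizer of $c_{ij}$, which has infinite index. By B.~H.~Neumann's lemma, finitely many cosets of infinite index subgroups do not cover $G$. So for some $g$ the points $y_i(g)$ are distinct. Taking $x=1$, we see that $h$ maps them all into the $D$-ball around $g$. This bounds $m$, and $L_0$ has finite index.

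For $l\in L_0$ we have $\gamma(xl)=\gamma(x)\alpha(l)$ for all $x$, and this formula shows that $\alpha\colon L_0\to G$ is a homomorphism. By \eqref{gam} with $g=1$, the restriction $h|_{L_0}$ is at finite distance from $\gamma(1)\alpha$. Since $h$ has bounded fibres and, by \eqref{gam}, coarsely dense image, $\alpha$ has finite kernel and finite index image.

Thus $\alpha$ induces an isomorphism of quasi-isometry groups $\QI(L)\cong\QI(G)$, and $\QI(G)=G$ by rigidity. The composition $L\to\QI(L)\cong G$ extends $\alpha$. It is an isomorphism if $L$ is rigid.
\end{proof}

Theorem \ref{Gd} follows from Propositions \ref{RC} and \ref{both}.

\section{Labelled graphs with random fibres}

From now on $\e=1/100$. Let $B$ be a finite symmetric subset of a group $H$ with $1\in B$, and let $\Omega$ be a right $H$-set. For a set $A$ of vertices of a graph, a \emph{$(B,C)$-map} $\psi\colon A\to\Omega$ is a map with fibres of size at most $C$ such that $\psi(j)\in\psi(i)B$ for all adjacent $i,j\in A$.

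\begin{lem}\label{count}
Suppose that each non-trivial element of $H$ fixes at most $n^2$ points of $\Omega$. Then at most $n^{5n}e^{O(n)}$ simple graphs on subsets of $\Z/n$ admit a $(B,C)$-map to $\Omega$. The implied constant depends only on $|B|$ and $C$.
\end{lem}

\begin{proof}
Given a graph and such a map $\psi$, record a rooted spanning forest, in at most $(n+2)^n$ ways. For each of its edges, record an element of $B$ relating the values of $\psi$, in at most $|B|^n$ ways. In a component whose root has image $\omega$, this determines elements $b_i\in H$ with $\psi(i)=\omega b_i$.

If $h\mapsto\omega h$ is injective on $\bigcup_i b_iB$, record this fact. Otherwise record $h\ne h'$ in that set with $\omega h=\omega h'$, and then record $\omega$ among the fixed points of $h'h^{-1}$. This gives at most $1+n^4|B|^2$ options per component.

In both cases the data determine, for each $i$, the set of $j$ in its component with $\psi(j)\in\psi(i)B$. This set has at most $C|B|$ elements and contains the neighbours of $i$. So at most $2^{C|B|n}$ graphs give the same data.
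\end{proof}

A labelling of an oriented graph by the basis of a free group $F$ is \emph{reduced} if reduced paths have reduced labels. A connected graph $\Theta$ with a reduced labelling determines a subgroup $\pi_1(\Theta)\le F$ up to conjugacy. The Schreier graph of $\pi_1(\Theta)\backslash F$ is $\Theta$ with trees attached.

\begin{prop}\label{graphs}
There is $k_0\in\N$, and for each $\mu\in(0,1)$ there is $M\in\N$, with the following property. Let $F$ be a malnormal free subgroup of rank $k_0$ in a group $H$, and let $L$ be a group. Let $B\subseteq H$ and $B'\subseteq L$ be finite symmetric sets containing $1$, let $C\in\N$, and let $\Lambda$ be a finite connected simple $3$-regular graph.

For all large $n$ there is a graph $\Delta$ on $V(\Lambda)\times\Z/n$, and a reduced labelling of the graph $\Gamma_0$ obtained by dividing each edge of $\Delta$ into $M$ edges, such that the following hold. Here the \emph{fibre} $\Delta_u$ is the subgraph induced on $\{u\}\times\Z/n$.
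\begin{enumerate}
\item[(G1)] Each fibre is connected and contains a cycle. Distinct fibres $\Delta_u,\Delta_{u'}$ are joined by a matching with at least $n-\sqrt n$ edges if $u,u'$ are adjacent, and by no edges otherwise.
\item[(G2)] Any two sets of at least $\e n$ vertices in the same fibre are joined by an edge.
\item[(G3)] Distinct reduced paths in $\Gamma_0$ with the same label have length less than $\mu\girth(\Gamma_0)$, and $\girth(\Gamma_0)\to\infty$ as $n\to\infty$.
\item[(G4)] Let $A$ be a set of at least $\e n$ vertices of $\Delta_u$. Let $\Theta\subseteq\Gamma_0$ be the subdivision of a connected subgraph of $\Delta$ disjoint from $\Delta_u$. Then $A$ has no $(B,C)$-map to $\pi_1(\Theta)\backslash H$ or to $H$, and no $(B',C)$-map to $L$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $d=56\e^{-6}$, $q=2d+5$ and $k_0=2q+1$. In each fibre place the cycle $\Z/n$, together with edges from $i$ to $\sigma(i)$ for $d$ random permutations $\sigma$. Over each edge of $\Lambda$ place a random perfect matching. All choices are uniform and independent. This gives a $q$-regular multigraph.

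Let $g=\lfloor\frac14\log_q n\rfloor$. Obtain $\Delta$ by deleting every random edge that lies on a cycle of length at most $g$. Then $\girth(\Delta)>g$. We first check that (G1), (G2) and (G4) hold with probability tending to $1$, the last one for all reduced labellings at once. Implied constants do not depend on $n$.

\emph{Property (G1).} Consider a cycle of length $l\le g$ with $j\ge1$ random edges, started at the end of one of them. It is specified by the initial fibre, $l$ directions, and the endpoints of those $j$ edges. There are at most $|V(\Lambda)|q^ln^j$ specifications, each realized with probability at most $(n-g)^{-j}$. So the expected number of deleted edges is $O(gn^{1/4})$. By Markov's inequality we may assume that at most $\sqrt n$ edges are deleted.

\emph{Property (G2).} Let $A,A'$ be subsets of a fibre of size at least $\e n$. By Hoeffding's inequality for sampling without replacement, $|\sigma(A)\cap A'|<\e^2n/2$ has probability at most $\exp(-\e^4n/2)$. Divide the permutations into $14\e^{-2}$ batches of size $4\e^{-4}$. The inequality holds for a whole batch with probability at most $e^{-2n}$, and there are at most $4^n$ pairs $(A,A')$. So we may assume that every batch gives at least $\e^2n/2$ edges for every pair. After the deletion,
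\begin{equation}\label{many}
\text{at least $6n$ random edges of $\Delta$ join $A$ to $A'$.}
\end{equation}

\emph{Property (G4).} Fix $u$ and condition on all permutations except those in the fibre over $u$. There remain $e^{O(n)}$ possibilities for the labelled graph $\Theta$.

Lemma \ref{count} applies to each $\pi_1(\Theta)\backslash H$. Indeed, $h\ne1$ fixes $\pi_1(\Theta)x$ only if $xhx^{-1}\in F$. By malnormality all such $x$ lie in one coset $Fx_0$, and we may choose $x_0$ so that $x_0hx_0^{-1}$ is cyclically reduced. The fixed points then correspond to the vertices of $\Theta$ at which this word labels a loop, and there are $O(n)$ of them. The lemma also applies to $H$ and $L$ acting on themselves.

By \eqref{many} with $A'=A$, a failure of (G4) means that one of $n^{5n}e^{O(n)}$ simple graphs, each with at least $6n$ edges, is formed by random edges in the fibre. A random permutation takes $j$ prescribed values with probability at most $(n-j)!/n!\le(e/n)^j$, and an edge can arise in $2d$ ways. So each such graph appears with probability at most $(2de/n)^{6n}$, and the total probability tends to $0$.

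\emph{Property (G3).} Fix $\Delta$ with the properties above. Orient its edges and colour them properly by $2q-1$ letters of the basis. Let $y,z$ be the two remaining letters. Label the subdivision of an edge of colour $x$ by $xwx$, where the words $w\in\{y,z\}^{M-2}$ are uniform and independent. This labelling is reduced.

Put $l=\lfloor\mu g/2\rfloor$. Distinct reduced paths $e_1\dots e_l$ and $e_1'\dots e_l'$ in $\Delta$ can have the same label only if $e_j$ and $e_j'$ are different unoriented edges for every $j$. Neither path repeats an edge, so we can choose at least $l/3$ pairwise disjoint pairs $\{e_j,e_j'\}$. The labels therefore agree with probability at most $2^{-(M-2)l/3}$. If $M$ is large in terms of $\mu$ alone, this is at most $n^{-4}$ for large $n$. There are at most $(|V(\Lambda)|nq^l)^2\le n^3$ pairs of paths, so some labelling distinguishes them all.

A reduced path of length at least $(l+2)M$ in $\Gamma_0$ crosses $l$ consecutive edges of $\Delta$, and a word $(xwx)^{\pm1}$ can be read only along an edge of $\Delta$. Hence such a path is determined by its label. Since $(l+2)M\le\mu gM$ for large $n$, (G3) follows.
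\end{proof}

\section{Regular maps to small cancellation quotients}

We begin with two lemmas in the setting of Theorem \ref{SC}. For $z\in\overline W$ and $\eta>0$, define the set of elements \emph{visible} from $z$ by
\[
\Vis(z,\eta)=\{g\in\overline H\mid (z|g\bar o)_w\ge\eta\delta\text{ for every apex }w\ne z\}.
\]
Let $J\le K$. We say that $A\subseteq\overline H$ \emph{lifts to} $J\backslash H$ if the natural map $J\backslash H\to\overline H$ has a section $\sigma$ over $A$ such that $\sigma(g\bar b)=\sigma(g)b$ whenever $g,g\bar b\in A$ and $|b|_Z\le\theta$.

\begin{lem}\label{lift}
\begin{enumerate}
\item[(a)] $\Vis(\bar c,90)$ lifts to $R\backslash H$.
\item[(b)] For distinct apices $v,v'\in\overline W$, the set $\Vis(v,99)\cap\Vis(v',99)$ lifts to $H$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\tilde z\in W$ have image $z$. Assume either that $\tilde z=c$ and $J=R$, or that $\tilde z$ is not an apex and $J=\{1\}$. We show that $\Vis(z,90)$ lifts to $J\backslash H$.

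Call a preimage $h\in H$ of $g\in\overline H$ \emph{$\alpha$-short} if $d(\tilde z,ho)<d(z,g\bar o)+\alpha$. If $h$ is $\delta$-short and $|b|_Z\le\theta$, then $hb$ is a $3\delta$-short preimage of $g\bar b$. So it suffices to prove that any two $3\delta$-short preimages $h_1,h_2$ of $g\in\Vis(z,90)$ satisfy $Jh_1=Jh_2$.

Put $x=g\bar o$ and $l=d(z,x)+3\delta$. Choose $1$-Lipschitz paths $p_j\colon[0,l]\to W$ from $\tilde z$ to $h_jo$. The triangle inequality gives
\[
t-3\delta\le d(z,\bar p_j(t))\le t,\qquad (\bar p_j(t)|x)_z\ge t-3\delta,\qquad (z|x)_{\bar p_j(t)}\le 2\delta .
\]
Hence $(\bar p_1(t)|\bar p_2(t))_z\ge t-4\delta$ and $d(\bar p_1(t),\bar p_2(t))\le8\delta$. Choose $k_t\in K$ with $d(k_tp_1(t),p_2(t))\le9\delta$, where $k_0=1$ and $k_l=h_2h_1^{-1}$.

If $|t-t'|\le\delta$, then $k=k_t^{-1}k_{t'}$ moves $p_1(t)$ by at most $20\delta$. Suppose $k\ne1$. By Theorem \ref{SC}(d), $k\in hRh^{-1}$ for some $h$ with $d(p_1(t),hc)\le21\delta$. The image $w$ of $hc$ satisfies $(z|x)_w\le23\delta$, so $w=z$ by visibility. Thus $\tilde z=c$, $t\le24\delta$ and $d(c,hc)\le45\delta$. It follows that $h\in Q$ and $k\in R=J$. So $k_t^{-1}k_{t'}\in J$ in all cases, and $k_l\in J$. This proves the claim, and with it (a).

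For (b), take a path from $v$ to $v'$ of length at most $d(v,v')+\delta$, and let $z$ be its point at arclength $1000\delta$. Then $z$ is not an apex, $(z|v')_v\ge999\delta$, and $(z|v)_w\ge999\delta$ for all apices $w\ne v$. Apply Theorem \ref{SC}(a) with middle point $v$ at each apex $w\ne v$, and with middle point $v'$ at the apex $v$. This gives $\Vis(v,99)\cap\Vis(v',99)\subseteq\Vis(z,98)$.
\end{proof}

Call a graph on $n$ vertices \emph{mixing} if any two sets of at least $\e n$ vertices are joined by an edge. Such a graph has the following property.

\begin{enumerate}
\item[$(*)$] If a set of vertices is partitioned into classes of size less than $2\e n$ with no edges between different classes, then it has fewer than $4\e n$ elements.
\end{enumerate}

Indeed, otherwise some union of classes has size in $[\e n,3\e n)$, and more than $\e n$ elements remain.

\begin{lem}\label{centre}
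Let $\varphi$ be a map from the $n$ vertices of a mixing graph to $\overline H$. Suppose that the points $x_i=\varphi(i)\bar o$ satisfy $d(x_i,x_j)\le\delta$ for adjacent $i,j$. Then there is an apex $v$ such that $\varphi(i)\in\Vis(v,100)$ for more than $(1-4\e)n$ vertices $i$.
\end{lem}

\begin{proof}
For an apex $v$, let $m(v)$ be the least radius of a closed ball around $v$ containing $x_i$ for at least $\e n$ vertices $i$. Choose $v$ with $m(v)<\inf m+\delta$, and write $|x|=d(v,x)$. Since the graph is mixing, fewer than $\e n$ vertices satisfy $|x_i|>m(v)+\delta$.

Call apices $w,w'$ \emph{linked} if $(w|w')_v\ge\min\{|w|,|w'|\}-102\delta$. We claim that if $w_0,\dots,w_l$ are distinct apices and consecutive ones are linked, then
\begin{equation}\label{chain}
(w_0|w_l)_v\ge b-105\delta,\qquad\text{where } b=\min_j|w_j|.
\end{equation}
We use induction on $l$, the case $l=0$ being trivial. Let $I=\{j\mid |w_j|<b+3\delta\}$. By induction, the ends of any subchain avoiding $I$ have Gromov product at least $b-102\delta$. If $i<j$ were consecutive elements of $I$, Theorem \ref{SC}(a) would give $(w_i|w_j)_v\ge b-104\delta$. Then $d(w_i,w_j)<214\delta$, which is impossible. So $I$ has one element. The chain consists of at most two links at that element and at most two subchains avoiding $I$. Three applications of Theorem \ref{SC}(a) give \eqref{chain}.

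For each $i$ with $\varphi(i)\notin\Vis(v,100)$, choose an apex $w(i)\ne v$ with $(v|x_i)_{w(i)}<100\delta$. Equivalently, $(x_i|w(i))_v>|w(i)|-100\delta$. If two such vertices are adjacent, their apices are linked. Partition these vertices according to the components of the linking relation on the chosen apices. By $(*)$, it suffices to show that each class has fewer than $2\e n$ elements.

Let $w$ be an apex of a component with $|w|$ minimal. For $i$ in the corresponding class, \eqref{chain} gives $(x_i|w)_v\ge|w|-106\delta$. Therefore
\[
d(w,x_i)\le|x_i|-|w|+212\delta\le|x_i|-3\delta .
\]
If the class had at least $2\e n$ elements, at least $\e n$ of them would satisfy $|x_i|\le m(v)+\delta$. Then $m(w)\le m(v)-2\delta$, contrary to the choice of $v$.
\end{proof}

We come to the main step of the proof.

\begin{prop}\label{key}
Let $(H,X)$ and $L$ be marked groups, let $F\h H$ be free of rank $k_0$, and let $C\in\N$. There are arbitrarily deep $N\lhd F$ such that $P=F/N$ and $\overline H=H/\ncl N$ have the following properties.
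\begin{enumerate}
\item[(a)] $P$ is torsion-free and hyperbolic.
\item[(b)] There is no $C$-regular map $(\overline H,X)\to L$.
\item[(c)] There are a finitely generated non-abelian free subgroup $S\le P$ and $D\in\N$ such that every $C$-regular map of $(\overline H,X)$ to itself is $D$-close on $S$ to some element of $\overline H$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $Z$, $r$ and $\kappa$ from Lemma \ref{retr}. We choose the parameters in the following order.
\begin{itemize}
\item Put $\mu=\lambda/(2\kappa)$ and take $M$ from Proposition \ref{graphs}.
\item Put $C'=CM\max|x|_X$, where $x$ ranges over the basis of $F$. Let $B$ and $B'$ be the balls of radius $C'$ in $(H,X)$ and $L$.
\item Choose $\theta\ge\max_{b\in B}|b|_Z$ such that $\Cay(H,Z)$ is $\theta$-hyperbolic and every subtree of the Cayley tree of $F$ is $\theta$-quasiconvex in it. This is possible because $F$ is quasi-isometrically embedded. Put $a=\kappa\theta$.
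\item Choose $\Lambda$ of girth greater than $7a+3$.
\item Take $n$ large, and take $\Delta$ and $\Gamma_0$ from Proposition \ref{graphs}.
\end{itemize}

Let $Q=\pi_1(\Gamma_0)\le F$, based at a vertex of $\Delta$. The universal cover of $\Gamma_0$ is a $Q$-invariant subtree $Y\ni1$ of the Cayley tree of $F$. By (G1), collapsing the fibres gives a map $\Gamma_0\to\Lambda$ inducing a surjection $Q\to\pi_1(\Lambda)$ with kernel $R\ne1$. Let $N$ be the normal closure of $R$ in $F$.

The group $S=Q/R$ is non-abelian and free of finite rank. It acts by deck transformations on $\Gamma=R\backslash Y$ and on the universal cover $T$ of $\Lambda$. Viewing $T$ as a metric tree, we have an $S$-equivariant $1$-Lipschitz map $\Gamma\to T$. The \emph{type} of a vertex $t\in T$ is its image $u\in\Lambda$. The preimage of $t$ in $\Gamma$ is the subdivision of a copy $\Delta_t$ of $\Delta_u$. Adjacency of vertices of the graphs $\Delta_t$ always refers to edges before subdivision.

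\emph{Step 1: small cancellation.} Put $g=\girth(\Gamma_0)$. Non-trivial elements of $R$ have translation length at least $g$ in the tree, so $\rho\ge g/\kappa$ by Lemma \ref{retr}(a).

Let $h\in F\setminus Q$. A segment in $Y\cap hY$ and its $h^{-1}$-translate project to distinct paths in $\Gamma_0$ with the same label. So the segment is shorter than $\mu g$. In a tree, the points of $Y$ within distance $s$ of $hY$ form a set of diameter at most $\diam(Y\cap hY)+2s$. Since $d_Z\le d_F\le\kappa d_Z$ on $F$, we get
\[
\diam(Y^{+100\theta}\cap hY^{+100\theta})\le\mu g+O(1)\le\lambda\rho/2+O(1)
\]
in $(H,d_Z)$, with $O(1)$ independent of $n$. For $h\notin F$ this diameter is $O(1)$ by Lemma \ref{retr}(b). So for large $n$, Theorem \ref{SC} applies to $(H,Z,Q,R,Y)$, with $K=\ncl N$. The same estimates show that it applies to $F$ with its basis. In particular, $P$ is torsion-free by Corollary \ref{tf}.

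By (G3), two reduced paths in $\Gamma$ of length at least $\mu g$ with the same label differ by a deck transformation. Thus $\Gamma$ satisfies the graphical condition $Gr'(1/8)$. By \cite[Lemma 2.15]{GS}, the natural map $\iota\colon V(\Gamma)\to P$ is injective. In particular $S$ embeds in $P$, and $\iota$ is $S$-equivariant.

By \cite[Lemma 2.4]{GS} and Greendlinger's lemma \cite[V.4]{LS}, every non-trivial reduced cyclic word in $N$ contains more than $5/8$ of the label of a simple cycle of $\Gamma$. Hence $N$ is as deep as we wish for large $n$, and $P$ embeds in $\overline H$. Dehn's algorithm also writes each $w\in N$ as a product of conjugates of labels of cycles of total length at most $4|w|$. The graph $\Gamma$ is quasi-isometric to the tree $T$, so it has a linear isoperimetric inequality with respect to cycles of bounded length. These cycles have finitely many labels. Therefore $P$ is finitely presented with linear Dehn function, which proves (a).

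If $f\colon\overline H\to L$ were $C$-regular, then $f\iota$ would be a $(B',C)$-map on a fibre, contrary to (G4). This proves (b).

For (c), let $f\colon\overline H\to\overline H$ be $C$-regular. Then $\varphi=f\iota$ is a $(B,C)$-map from $\bigcup_tV(\Delta_t)$ to the right $H$-set $\overline H$.

\emph{Step 2: all fibres select the same apex.} By (G2), Theorem \ref{SC}(c) and Lemma \ref{centre}, for each vertex $t\in T$ there is an apex $v_t$ such that
\[
A_t=\{i\in V(\Delta_t)\mid\varphi(i)\in\Vis(v_t,100)\}
\]
has more than $(1-4\e)n$ elements. Let $t,t'$ be adjacent. At least $n-\sqrt n-8\e n\ge\e n$ vertices of $A_t$ are matched to vertices of $A_{t'}$, and $\varphi$ sends them into $\Vis(v_t,99)\cap\Vis(v_{t'},99)$. If $v_t\ne v_{t'}$, Lemma \ref{lift}(b) gives a $(B,C)$-map from this set of vertices to $H$, contrary to (G4).

So $v_t$ does not depend on $t$. Composing $f$ with a translation, we may assume $v_t=\bar c$. By Lemma \ref{lift}(a), $\varphi$ lifts to a $(B,C)$-map
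\[
\psi\colon\bigcup_tA_t\to R\backslash H .
\]

\emph{Step 3: each fibre concentrates near a point of $T$.} Let $p\colon H\to Y$ be $r$ followed by the nearest point projection in the tree. It is $Q$-equivariant, and $d_F(p(h),p(hb))\le a$ for $b\in B$. It induces a map $R\backslash H\to\Gamma\to T$. Let $\tau(i)\in T$ be the image of $\psi(i)$. Then $d(\tau(i),\tau(j))\le a$ for adjacent $i,j$.

Choose $m_t\in T$ such that each component of $T\setminus\{m_t\}$ contains $\tau(i)$ for at most half of the $i\in A_t$. Call $i\in A_t$ \emph{far} if $d(\tau(i),m_t)>a$. A far vertex mapped into a given component is not adjacent to any vertex of $A_t$ mapped outside it. By (G2), each component therefore receives fewer than $\e n$ far vertices. By $(*)$, the set $A_t'$ of vertices of $A_t$ that are not far has more than $(1-8\e)n$ elements.

\emph{Step 4: a vertex $t^*$ of the same type as $t$ lies within $2a+1$ of $m_t$.} Suppose not. Let $T_t$ be the smallest subcomplex of $T$ containing the ball of radius $2a$ around $m_t$. It has diameter at most $4a+2$, so it embeds in $\Lambda$, and it misses the type $u$ of $t$. Its preimage $\Theta\subseteq\Gamma$ is connected and embeds in $\Gamma_0$ away from $\Delta_u$.

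Let $Y_\Theta$ be a component of the preimage of $\Theta$ in $Y$. Its stabilizer $J$ in $R$ represents $\pi_1(\Theta)$. For $i\in A_t'$, choose a representative $h_i$ of the coset $\psi(i)$ with $p(h_i)\in Y_\Theta$.

If $i,j\in A_t'$ are adjacent, then $h_j=kh_ib$ with $k\in R$ and $b\in B$. The segment from $p(h_i)$ to $p(h_ib)$ projects into $T_t$, so $p(h_ib)\in Y_\Theta$. Since $kp(h_ib)=p(h_j)\in Y_\Theta$, we have $k\in J$. Thus $i\mapsto Jh_i$ is a $(B,C)$-map $A_t'\to J\backslash H$, contrary to (G4).

\emph{Step 5: the map $t\mapsto t^*$ is a deck transformation.} Let $t,t'$ be adjacent. Some vertex of $A_t'$ is matched to a vertex of $A_{t'}'$. Hence $d(m_t,m_{t'})\le3a$ and $d(t^*,(t')^*)\le7a+2$. The vertex $t^*$ has a neighbour of the same type as $t'$. Distinct vertices of one type are more than $7a+3$ apart, so this neighbour is $(t')^*$. Thus $t\mapsto t^*$ is a graph morphism commuting with the covering $T\to\Lambda$. So there is $s_0\in S$ with $t^*=s_0t$ for all $t$.

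\emph{Step 6: passing to the word metric.} In this step, ``bounded'' means bounded independently of $f$ and of $s\in S$. Let $t_0\in T$ be the image of the base vertex of $\Gamma$, and put $t=st_0$.

There are $i\in A_t'$ and $h\in B^{2n}\setminus\{1\}$ with $\psi(i)h=\psi(i)$. Otherwise, lifting $\psi$ along a spanning forest of the subgraph induced on $A_t'$ would give a $(B,C)$-map $A_t'\to H$, contrary to (G4). Write $\psi(i)=Rx$, so that $k=xhx^{-1}\in R\setminus\{1\}$. We now compare $\varphi(i)=\bar x$ with $s_0s$.

By malnormality, $h$ determines the coset $Fx$ and hence the element $r(x)^{-1}x$. So $d_X(x,r(x))$ is bounded. The axis of $k$ in the tree lies in $Y$, and
\[
d_F(r(x),kr(x))=d_F(r(x),r(xh))\le2na .
\]
So $d_F(r(x),p(x))\le na$. Finally, the vertex $Rp(x)$ of $\Gamma$ lies over the ball of radius $3a+1$ around $t^*=s_0st_0$. The preimage in $\Gamma$ of the corresponding ball around $t_0$ is finite. So the image of $p(x)$ in $\overline H$ is at bounded distance from $s_0s$.

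Together these estimates bound $d_X(\varphi(i),s_0s)$. The connected graph $\Delta_t$ contains both $i$ and $\iota^{-1}(s)$, so $d_X(f(s),\varphi(i))\le nC'$. Hence $d_X(f(s),s_0s)$ is bounded, which proves (c).
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal S=\overline{\mathcal C}$ with $\mathcal C$ flexible. Fix $C\in\N$, a marked group $L$, a group $(H,X)\in\mathcal C$, and an open neighbourhood $\mathcal O$ of $(H,X)$. Take $F\h H$ of rank $k_0$ as in (F1). By Proposition \ref{key} and Theorem \ref{fill}, there is a quotient $(\overline H,X)\in\mathcal C\cap\mathcal O$ with subgroups $S\le P\h\overline H$ and a constant $D$ as in that proposition.

Let $U$ be a finite set of words in $X^{\pm1}$ generating $S$. By Lemma \ref{suit}, (L1) holds for some $m$, and (L2) holds by Proposition \ref{key}(c). Thus $\overline H$ satisfies the open condition $\mathrm L(C,U,D,m)$.

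The subgroup $S$ is suitable by Lemma \ref{suit}. So (F2) gives a quotient $(G,X)\in\mathcal C\cap\mathcal O$ of $\overline H$ that satisfies $\mathrm L(C,U,D,m)$ and is generated by $U$. By Lemma \ref{local}(b), every $C$-regular map $G\to G$ is within $D$ of a left translation. Non-trivial conjugacy classes of $G$ are infinite, so $G$ satisfies $\mathrm L(C,X,\max\{C,D\},m')$ for some $m'$. Hence $\mathcal R_C\cap\mathcal S$ is open and dense in $\mathcal S$. Part (a) follows from Proposition \ref{RC} and the Baire category theorem, and part (b) from Proposition \ref{both}.

Let $\mathcal E_C\subseteq\mathcal S\times\G$ be the set of pairs $(G,L)$ admitting a $C$-regular map $G\to L$. It is closed by Lemma \ref{compact}. The group $\overline H$ above has no $C$-regular map to $L$, so
\begin{equation}\label{nd}
\{G\in\mathcal S\mid (G,L)\in\mathcal E_C\}\text{ is nowhere dense in $\mathcal S$ for every }L\in\G .
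\end{equation}
Therefore $\bigcup_C\mathcal E_C$ meets $\mathcal S\times\mathcal S$ in a meagre set. This set contains the diagonal, so $\mathcal S$ is perfect. Given a comeagre subset of a non-empty perfect Polish space and a meagre binary relation on it, Mycielski's theorem \cite[Theorem 19.1]{Kec} provides a Cantor set in that subset in which no two distinct points are related. Applying it to the intersection of the given comeagre set with $\mathcal D$ proves (c).
\end{proof}

\section{Flexible sets and rigid monsters}

As in \cite[Section 4]{MOW}, let $\mathcal K$ be the set of $(H,(a,b))\in\mathcal H_{tf}$ in which $\langle a\rangle$ is malnormal.

\begin{prop}\label{examples}
The following sets are flexible:
\begin{enumerate}
\item[(a)] the set of all members of $\mathcal A_0$ having any prescribed combination of the properties ``hyperbolic'', ``finitely presented'' and ``torsion-free'';
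\item[(b)] the set $\mathcal K$;
\item[(c)] the intersection of a flexible set with an open set, or with the set of marked quotients of a given marked group.
\end{enumerate}
\end{prop}

\begin{proof}
(a) For (F1), take any free $F\h H$ of the required rank. The fillings in question lie in $\mathcal A_0$ by Theorem \ref{fill}(a) and Lemma \ref{suit}. Torsion-freeness is preserved by Theorem \ref{fill}(c). Finite presentability is preserved because $F/N$ is finitely presented. If $H$ is hyperbolic, then $F$ is quasiconvex and malnormal, so $H$ is hyperbolic relative to $F$ \cite[Theorem 7.11]{Bow12}. By Theorem \ref{fill}(b), the filling is hyperbolic relative to a hyperbolic group, hence hyperbolic.

For hyperbolic groups, (F2) is Olshanskii's theorem \cite{Ols} in the form of \cite[Theorem 4.6]{MOW}. It gives a quotient in $\mathcal H_0$ onto which $S$ surjects and into which a given finite set injects. The quotient is torsion-free if $H$ is, and the centralizers of the elements of the finite set map onto the centralizers of their images.

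In the other cases we use \cite[Theorem 1.5]{Hul}. By adding finitely many relations, it produces an acylindrically hyperbolic quotient into which a given finite set injects and in which the image of $S$ is suitable and contains $X$. Every element of finite order in this quotient lifts to an element of the same order.

(b) In a torsion-free hyperbolic group, $\langle a\rangle$ is malnormal if and only if it is the centralizer of $a$. So (F2) again follows from Olshanskii's theorem. For (F1), take $F*F'\h H$ with both factors free of rank $k$. By malnormality, one factor, say $F$, meets all conjugates of $\langle a\rangle$ trivially. Then $H$ is hyperbolic relative to $\{F,\langle a\rangle\}$ by \cite[Theorem 7.11]{Bow12}. By Theorem \ref{fill}(b), $\langle a\rangle$ remains peripheral, hence malnormal, in deep fillings.

(c) This is immediate from the definition and Theorem \ref{fill}(c).
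\end{proof}

\begin{proof}[Proof of Corollary \ref{monsters}]
The four algebraic properties in the first claim are generic in $\overline{\mathcal H}_0$ by \cite[Proposition 1.3]{MOW}, and $\overline{\mathcal H}_0$ has a comeagre elementary equivalence class by \cite[Theorem 2.9]{Osi21}. Torsion-free Tarski Monsters are generic in $\overline{\mathcal K}$ by the proof of \cite[Corollary 4.10]{MOW}. Apply Theorem \ref{main}(c) to these two closed sets.
\end{proof}

\begin{proof}[Proof of Corollary \ref{emb}]
The quotient of a finitely generated acylindrically hyperbolic group $H$ by its finite radical lies in $\mathcal A_0$ \cite[Lemma 5.10]{Hul}. So the marked quotients of $H$ in $\mathcal A_0$ form a non-empty flexible set. Its closure consists of quotients of $H$, and Theorem \ref{main}(c) applies.

Every countable group embeds in an infinite finitely generated simple group $A$ \cite[IV.3]{LS}. Fix $a\in A\setminus\{1\}$. The marked quotients of $A*\Z$ that lie in $\mathcal A_0$ and satisfy $a\ne1$ form a non-empty flexible set. The element $a$ survives in every group in its closure, so all these groups contain $A$. Apply Theorem \ref{main}(c) again.
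\end{proof}

Finally, we show that the hypothesis of \cite[Theorem 1.1]{MOW} does not suffice for Theorem \ref{main}.

\begin{ex}\label{sharp}
By \cite[Example 5.4]{MOW}, there is a non-empty compact perfect set $\mathcal U\subseteq\G$ of pairwise quasi-isometric groups. Let $\mathcal S_0$ be the closure of the set of members of $\mathcal H_0$ marked by two generators. With concatenated markings, the groups $G\times Q$ with $G\in\mathcal S_0$ and $Q\in\mathcal U$ form a closed set $\mathcal S$ homeomorphic to $\mathcal S_0\times\mathcal U$.

By \eqref{nd}, there are groups $G'\in\mathcal S_0$ arbitrarily close to $G$ with no regular map to $G\times Q$. So every non-empty open subset of $\mathcal S$ contains two non-quasi-isometric groups. On the other hand, by the Kuratowski--Ulam theorem, every comeagre subset of $\mathcal S$ contains $G\times Q$ for some fixed $G$ and uncountably many $Q$. These groups are quasi-isometric. They are not all isomorphic, since isomorphism classes in $\G$ are countable.
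\end{ex}

\end{document}
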